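# Sharp integral conditions for the persistence of scalar curvature lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang and Lee proved that a lower bound on scalar curvature passes to a $C^0$ limit if its defect tends to zero in $L^{n/2}$. We show that every exponent $p>1$ suffices, and that the statement fails for $p=1$. For uniformly bi-Lipschitz metrics that converge only in measure, we show that the critical exponent is $\frac32-\frac1n$. In particular, the bi-Lipschitz form of Gromov's question on convergence in measure has a positive answer in every dimension $n\ge3$.

## 1. Introduction

Let $M$ be a smooth manifold of dimension $n\ge3$. We write $R(g)$ for scalar curvature and $s_\pm=\max(\pm s,0)$. Two metrics $g,h$ are *$\Lambda$-equivalent* if $\Lambda^{-1}g\le h\le\Lambda g$.

### Previous results

Let $g_i,g$ be $C^2$ metrics and let $\kappa$ be continuous. Gromov [G1] proved that $R(g_i)\ge\kappa$ and $g_i\to g$ in $C^0_{loc}$ imply $R(g)\ge\kappa$. Bamler [B] gave a proof by Ricci flow. The best extensions known to me in the two directions studied here are the following.

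* **Integral bounds.** Huang and Lee [HL] replaced $R(g_i)\ge\kappa$ by $(R(g_i)-\kappa)_-\to0$ in $L^{n/2}_{loc}$. For closed $M$ and constant $\kappa$, they also showed that it suffices to have, for some $\theta>0$,
$$\sup_{x,r}\ r^{2-n-2\theta}\int_{B(x,r)}(R(g_i)-\kappa)_-\to0. \tag{1}$$
* **Convergence in measure.** Gromov [G2, §3.1.3] asked whether convergence in measure is enough, especially when the $g_i$ are all $\Lambda$-equivalent to $g$. For pointwise lower bounds and $\Lambda$ close to $1$, this was proved by Mazurowski and Yao [MY1] for $n=3$ and by Lee [L] for all $n$. Mazurowski and Yao [MY2] then allowed arbitrary $\Lambda$, for closed three-manifolds with $R(g_i)\ge0$. They also showed that convergence in measure alone is not enough.

### New results

**Theorem 1.** *Let $1<p<\infty$, and let $C^2$ metrics $g_i$ converge in $C^0_{loc}$ to a $C^2$ metric $g$. If $R(g_i)\ge f_i$ and $f_i\rightharpoonup f$ weakly in $L^p_{loc}$, then $R(g)\ge f$ almost everywhere. If $g$ is only in $C^0\cap W^{1,2}_{loc}$, the conclusion holds in the sense of distributions.*

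Taking $f_i=\min(R(g_i),\kappa)$ gives the theorem of Huang and Lee with $n/2$ replaced by any $p>1$. Now put
$$p_*=\frac32-\frac1n .$$

**Theorem 2.** *Let $p>1$ and let $\kappa$ be continuous. Let $g_i$ be $C^2$ metrics that are $\Lambda$-equivalent to a $C^2$ metric $g$ and converge to it locally in measure. Suppose that $(R(g_i)-\kappa)_-\to0$ in $L^p_{loc}$. Then $R(g)\ge\kappa$ in each of the following cases:*

*(a) $p\ge1+C_n(\Lambda-1)$, where $C_n$ depends only on $n$;*

*(b) $p>p_*$, with $\Lambda$ arbitrary.*

For $n\ge4$, part (b) appears to be new even when $R(g_i)\ge0$ pointwise. The next result shows that these ranges are sharp.

**Theorem 3.** *Let $(M,g)$ be any smooth closed Riemannian manifold and let $\kappa$ be any real number. Suppose that*

*(a) $1<\Lambda\le2$ and $1\le p\le1+c_n(\Lambda-1)$, where $c_n>0$ depends only on $n$; or*

*(b) $1\le p<p_*$ and $\Lambda$ is sufficiently large in terms of $n$ and $p$.*

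*Then there are smooth metrics $g_i$, $\Lambda$-equivalent to $g$ and converging to it in measure, with $(R(g_i)-\kappa)_-\to0$ in $L^p$. Moreover:*

*(c) There are smooth metrics $g_i\to g$ in $C^0$ such that $(R(g_i)-\kappa)_-\to0$ in $L^1$ and (1) holds with $\theta=0$.*

So under $C^0$ convergence, the admissible exponents are exactly $p>1$. Under convergence in measure, the critical exponent exceeds $1$ by an amount comparable to $\Lambda-1$ as $\Lambda\to1$, and it tends to $p_*$ as $\Lambda\to\infty$. We do not determine its exact value for fixed $\Lambda>1$, and we leave open the endpoint $p=p_*$ for large $\Lambda$.

### Methods and credit

Section 2 follows the Ricci–DeTurck strategy of [B, HL]. The new ingredient is Lemma 4.

Section 3 uses the Bott–Dirac operator [W, HKT]. Localizing a Dirac operator by a large potential is in the spirit of [CZ]. Conformal blow-up along a singular set, and the codimension $3-\frac2n=2p_*$, occur in work on singular $L^\infty$ metrics [WWX, KWW].

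Section 4 iterates a negative-mass version of the Einstein–Straus vacuole [ES].

### Notation

The Euclidean metric is $\delta$, and $B_r=B(0,r)$. Put $N=\frac n{n-2}$ and $\gamma=\frac4{n-2}$. Then $2N=\gamma+2=1/(p_*-1)$, and
$$R(u^\gamma g)=u^{-\gamma}\big(R(g)-(n-1)\gamma\,u^{-1}\Delta_gu\big).\tag{2}$$
Fix a smooth nondecreasing function $S$ on $\mathbb R$ with $S(s)=1$ for $s\le0$ and $S(s)=s$ for $s\ge2$. The positive constants $c,C$ may change from line to line.

## 2. Proof of Theorems 1 and 2(a)

On $\mathbb T^n=\mathbb R^n/\mathbb Z^n$, the Ricci–DeTurck flow is $\partial_tg=-2\operatorname{Ric}+\mathcal L_Wg$, where $W^k=g^{ab}\Gamma^k_{ab}$. We use the following existence theorem ([KL, Theorem 4.3], applied to periodic data; see also [Si] and [B, Lemma 2]). If $g_0$ is smooth and $|g_0-\delta|\le\varepsilon\le\varepsilon_0(n)$, then the flow exists smoothly for $t\in[0,1]$, and
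$$|g(t)-\delta|\le C\varepsilon,\qquad|\partial g|^2+|\partial^2g|\le C/t,\qquad C=C(n).\tag{3}$$

Put $L=\partial_t-g^{ab}\partial_a\partial_b$ and $h=g(t)-\delta$. The standard evolution equations give
$$|Lh|\le C|\partial h|^2,\qquad LR=2|\operatorname{Ric}|_g^2\ge0.$$
After decreasing $\varepsilon_0$, we get $L|h|^2\le-|\partial h|^2$. In particular $|h|\le\varepsilon$ for all $t$.

**Lemma 4.** *There is $c_0=c_0(n)\in(0,\varepsilon_0]$ with the following property. Let $1<q\le2$ and $0<\varepsilon\le c_0(q-1)$. If $v>0$ is smooth and $Lv\le0$, then $z=v^q\exp(|h|^2/\varepsilon)$ satisfies*
$$\partial_tz\le\partial_a(g^{ab}\partial_bz).$$

*Proof.* Let $\psi=|h|^2/\varepsilon$ and $\zeta=d\log z=q\,d\log v+d\psi$. Then $|d\psi|\le2|\partial h|$ and $L\log v\le|d\log v|_g^2$. Hence
$$\frac{Lz}z=L\log z-|\zeta|_g^2\le\frac1q|\zeta-d\psi|_g^2-|\zeta|_g^2-\frac{|\partial h|^2}\varepsilon .$$
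Since $|\partial_ag^{ab}|\le C|\partial h|$,
$$\begin{aligned}\frac{\partial_tz-\partial_a(g^{ab}\partial_bz)}z&\le-\frac{q-1}q|\zeta|_g^2+C|\zeta|_g|\partial h|+\Big(C-\frac1\varepsilon\Big)|\partial h|^2\\&\le\Big(\frac{C'}{q-1}-\frac1\varepsilon\Big)|\partial h|^2 .\end{aligned}$$
This is nonpositive if $c_0\le1/C'$. ∎

In coordinates, $R(g)\sqrt{\det g}$ has the form $\partial_a(A^a(g)\partial g)+B(g)(\partial g,\partial g)$ with $A,B$ smooth. This defines $R(g)\,dv_g$ as a distribution for $W^{1,2}$ metrics equivalent to $\delta$ (see [LL]). The distribution is continuous under $W^{1,2}$ convergence of uniformly equivalent metrics.

**Proposition 5.** *Let $q,\varepsilon$ be as in Lemma 4, with $c_0(n)$ small enough. Let $g_i$ be smooth metrics on $\mathbb T^n$ with $|g_i-\delta|\le\varepsilon$, converging in $L^2$ to $g\in W^{1,2}$. Let $k\in\mathbb R$. Suppose that $(R(g_i)-k)_-^q\le G_i$ on an open set $U$, where $G_i\rightharpoonup G$ weakly in $L^1(U)$. Then $R(g)\ge k-e^\varepsilon G^{1/q}$ on $U$, in the sense of distributions.*

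*Proof.* Let $g_i(t)$ be the flow starting at $g_i$.

*Step 1: a local estimate.* For $0<\eta\le1$ put
$$v=\tfrac12\Big(k-R+\sqrt{(k-R)^2+\eta^2}\Big),\qquad R=R(g_i(t)).$$
This is a positive, convex, increasing function of $k-R$, so $Lv\le0$. Let $z$ be as in Lemma 4. By (3), $z\le Ct^{-2}$.

Take $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$, and put $E(t)=\int\chi^{16}z\,dx$. Lemma 4 and (3) give
$$E'\le\int z\,\partial_b(g_i^{ab}\partial_a\chi^{16})\le Ct^{-1/2}\int(\chi^{16}z)^{7/8}z^{1/8}\le Ct^{-3/4}(1+E),$$
with $C$ independent of $i$ and $\eta$. Integrating and letting $\eta\to0$,
$$1+\int\chi^{16}(R(g_i(t))-k)_-^q\le e^{Ct^{1/4}}\Big(1+e^\varepsilon\int\chi^{16}G_i\Big).\tag{4}$$

*Step 2: there are times $s_i\to0$ with $g_i(s_i)\to g$ in $W^{1,2}$.* (For related estimates see [LS].) Put $d_i(t)=g_i(t)-g$, so that $|d_i|\le2\varepsilon$. Pair the flow equation with $d_i$ and integrate by parts. Use $|\partial g_i|^2\le2|\partial d_i|^2+2|\partial g|^2$ and the smallness of $\varepsilon$. This gives
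$$\frac d{dt}\|d_i\|_2^2+\|\partial d_i\|_2^2\le-2\int g_i^{ab}\langle\partial_ad_i,\partial_bg\rangle+C\int|d_i||\partial g|^2.\tag{5}$$
The right side is at most $\frac12\|\partial d_i\|_2^2+C$.

Let $t_i=\|d_i(0)\|_2+1/i$ and $D_i(x,\tau)=d_i(x,t_i\tau)$ for $\tau\in[0,1]$. By the last bound, $\sup_\tau\|D_i(\cdot,\tau)\|_2\to0$, and $\partial D_i$ is bounded in $L^2(\mathbb T^n\times[0,1])$. Hence $\partial D_i\rightharpoonup0$.

On the other hand, $(g+D_i)^{ab}\partial_bg$ converges strongly in $L^2$, and $\iint|D_i||\partial g|^2\to0$, both by dominated convergence. Averaging (5) over $[0,t_i]$ therefore gives $\iint|\partial D_i|^2\to0$. This yields the times $s_i$.

*Step 3: the limit.* By (4), a subsequence of $w_i=(R(g_i(s_i))-k)_-$ converges weakly in $L^q_{loc}(U)$ to some $w$. Moreover $\int\chi^{16}w^q\le e^\varepsilon\int\chi^{16}G$ for every $\chi$, so $w^q\le e^\varepsilon G$ almost everywhere. By Step 2, the inequality $R(g_i(s_i))\ge k-w_i$ passes to the limit in distributions. ∎

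To use Proposition 5 near a point $x_0\in M$, choose coordinates with $g(x_0)=\delta$. Replace $g_i$ by $\delta+\phi(g_i-\delta)$, and $g$ likewise, where $\phi$ is a cutoff with small support that equals $1$ near $x_0$. These are metrics on $\mathbb T^n$. Then mollify each $g_i$, changing the metric and its scalar curvature by at most $1/i$. This does not affect any of the limits below.

**Proof of Theorem 2(a).** We may assume $p\le2$, since larger $p$ are covered by (b). Near $x_0$ we have $|g_i-\delta|\le\sqrt n(\Lambda-1)+o(1)$ as $x\to x_0$, uniformly in $i$. Take $C_n=2\sqrt n/c_0$. Then Proposition 5 applies with $q=p$, $\varepsilon=c_0(p-1)$, $G=0$ and any $k<\kappa(x_0)$. ∎

**Proof of Theorem 1.** Fix $1<q<\min(p,2)$ and $k\ge1$. Along a subsequence, $(k-f_i)_+^q\rightharpoonup G_k$ in $L^{p/q}_{loc}$. For each small $\varepsilon$, Proposition 5 gives $R(g)\ge k-e^\varepsilon G_k^{1/q}$ near every point, hence on all of $M$. Let $\varepsilon\to0$ and use the concavity of $s^{1/q}$:
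$$R(g)\ge k-G_k^{1/q}\ge\frac{k^q-G_k}{qk^{q-1}}.\tag{6}$$

The right side of (6) is the weak limit of $T_k(f_i)$, where
$$T_k(s)=\int_0^s(1-\sigma/k)_+^{q-1}\,d\sigma .$$
As $k\to\infty$, $T_k(s)\to s$ locally uniformly. Also $|T_k(s)|\le(1+|s|)^q$. Since $q<p$, it follows that
$$\sup_s\frac{|T_k(s)-s|}{1+|s|^p}\to0 .$$
The $f_i$ are bounded in $L^p_{loc}$, so the right side of (6) tends to $f$ in $L^1_{loc}$ as $k\to\infty$. ∎

## 3. Proof of Theorem 2(b)

We derive from index theory a scalar inequality that survives convergence in measure. We then show that this inequality detects the scalar curvature of the limit.

Let $\Omega=B_{r_0}\subset\mathbb R^n$ with $r_0\le1$, and set
$$\omega=(r_0^2-|x|^2)^{-2},\qquad F_0(x)=\omega x,\qquad\mathcal H=\{u\in W^{1,2}(\Omega):\omega u\in L^2\}.$$
Cutting off near $\partial\Omega$ shows that $C_c^\infty(\Omega)$ is dense in $\mathcal H$. For $F:\Omega\to\mathbb R^n$, let $\|dF\|_g$ be the trace norm, that is, the sum of the singular values of $dF:(T_x\Omega,g)\to(\mathbb R^n,\delta)$.

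### 3.1. An inequality from index theory

**Lemma 6.** *Let $g$ be a smooth metric on $\overline\Omega$, and let $F-F_0$ be smooth on $\overline\Omega$. Then some nonzero $u\in\mathcal H$ satisfies*
$$\int_\Omega\Big(|\nabla u|^2+\big(\tfrac14R(g)+|F|^2-\|dF\|_g\big)u^2\Big)dv_g\le0.\tag{7}$$

*Proof.* First consider a smooth pair $(g,F)$ on all of $\mathbb R^n$ that equals $(\delta,\lambda x)$ outside a compact set, with $\lambda>0$.

On $\bigwedge^*\mathbb R^n$, let $c(v)=v\wedge{}-\iota_v$ and $\hat c(v)=v\wedge{}+\iota_v$. These two Clifford actions anticommute. The orthonormal frame $e_a=g^{-1/2}\partial_a$ and the action $c$ make the trivial bundle $\bigwedge^*\mathbb R^n$ a sum of spinor bundles. Give it the spin connection, and let $D$ be the Dirac operator. The connection form is quadratic in $c$, so $\hat c(v)$ is parallel for constant $v$. By the Lichnerowicz formula, $\mathcal B=D+\hat c(F)$ satisfies
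$$\mathcal B^2=\nabla^*\nabla+\tfrac14R+|F|^2+\sum_ac(e_a)\,\hat c(dF(e_a)).\tag{8}$$
By the singular value decomposition, the last term has operator norm at most $\|dF\|_g$.

By completeness and (8), $\mathcal B$ is self-adjoint on $\{\psi\in W^{1,2}:|x|\psi\in L^2\}$ and has compact resolvent. It exchanges even and odd forms. The index of its even-to-odd part is constant along the linear homotopy from $(g,F)$ to $(\delta,\lambda x)$.

At $(\delta,\lambda x)$ we have $\mathcal B^2=-\Delta+\lambda^2|x|^2+\lambda(2\deg-n)$. Its kernel is spanned by the $0$-form $e^{-\lambda|x|^2/2}$. So the index is $1$, and $\mathcal B\psi=0$ has a nonzero solution. By (8) and Kato's inequality, $u=|\psi|$ satisfies (7) with $\mathbb R^n$ in place of $\Omega$.

Now let $g,F$ be as in the lemma. Extend $g-\delta$ and $\phi=F-F_0$ to $\mathbb R^n$ with compact support, keeping $g$ positive definite. For large $j$ put
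$$\omega_j=j^2\,S\big(j(r_0^2-|x|^2)\big)^{-2},\qquad F_j=\omega_jx+\phi .$$
Then $\omega_j=j^2$ outside $\Omega$. On each compact subset of $\Omega$, $F_j=F$ for large $j$. Since $\|dF_j\|_g\le C\omega_j^{3/2}$, we have, uniformly in $j$,
$$\tfrac14R+|F_j|^2-\|dF_j\|_g\ge c\,\omega_j^2(1+|x|^2)-C .$$

Let $u_j$ be the function found above for $(g,F_j)$, normalized in $L^2$. Then $\int\big(|\nabla u_j|^2+\omega_j^2(1+|x|^2)u_j^2\big)\le C$. A subsequence converges weakly in $W^{1,2}$, strongly in $L^2$ and almost everywhere. The limit $u$ is nonzero and vanishes outside $\Omega$. Fatou's lemma gives $u\in\mathcal H$ and (7). ∎

Let $P>0$ be smooth on $\overline\Omega$, and put $\ell=\log P$. Apply Lemma 6 to the metric $P^\gamma g$, and write the resulting function as $u/P$. In terms of $g$, its Dirichlet energy is
$$\int|\nabla u-u\nabla\ell|^2=\int|\nabla u-\tfrac12u\nabla\ell|^2+\int\Big(\frac{\Delta P}{2P}+\frac14|\nabla\ell|^2\Big)u^2,$$
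by integration by parts. Using (2), we obtain a nonzero $u\in\mathcal H$ with
$$\int_\Omega\big(|\nabla u-\tfrac12u\nabla\ell|^2+Vu^2\big)dv_g\le0,\tag{9}$$
where
$$V=\frac{R(g)}4-\frac N2\frac{\Delta P}P+\frac14|\nabla\ell|^2+P^\gamma|F|^2-P^{\gamma/2}\|dF\|_g .\tag{10}$$

### 3.2. Passing to the limit

**Proposition 7.** *Let $g_i$ be smooth metrics on $\overline\Omega$, uniformly equivalent to $\delta$, with $g_i\to g$ in measure. Suppose that $w_i=(R(g_i)-k)_-\to0$ in $L^p(\Omega)$, where $k\in\mathbb R$ and $p_*<p<\infty$. Then some nonzero $u\in\mathcal H$ satisfies*
$$\int_\Omega\big(|\nabla u|_g^2+V_0u^2\big)dv_g\le0,\qquad V_0=\tfrac k4+|F_0|^2-\|dF_0\|_g.\tag{11}$$

*Proof.* *Step 1: choice of $P$ and $F$.* Choose smooth $\mu_i$ with $w_i^p\le\mu_i\le w_i^p+1/i$. Solve
$$-\Delta_{g_i}P_i=\mu_i\ \text{ in }\Omega,\qquad P_i=1\ \text{ on }\partial\Omega .$$
Then $P_i\ge1$. Stampacchia's estimate for divergence-form equations [St] gives $\|P_i-1\|_{W^{1,1}}\le C\|\mu_i\|_{L^1}\to0$. Its constant depends only on $\Omega$ and the ellipticity bounds.

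The hypothesis $p>p_*$ means that $1/(p-1)<\gamma+2$. Fix $\beta\in(\frac12,1)$ with
$$1/(p-1)<\gamma+2\beta .$$
We drop the index $i$ for now, and put $\Pi=P^{\gamma/2+\beta}$. For a point $y\in B_{r_0/2}$ to be chosen later, set
$$e(x)=\frac{x-y}{\sqrt{|x-y|^2+(\max\Pi)^{-2}}},\qquad F=F_0+(P^\beta-1)e .$$

*Step 2: a lower bound for $V$.* The constants in this step are independent of $i$ and $y$. We have
$$|e|\le1,\qquad|de|\le\frac C{|x-y|},\qquad1-|e|^2\le\frac1{\Pi|x-y|}.$$
Also $\langle F_0,e\rangle\ge0$ when $|x|\ge r_0/2$, so $\langle F_0,e\rangle\ge-C$ on $\Omega$. Therefore
$$|F|^2\ge c\,\omega^2+P^{2\beta}|e|^2-CP^\beta,$$
$$\|dF\|\le C\omega^{3/2}+\beta P^\beta|\nabla\ell|+\frac{CP^\beta}{|x-y|}.$$

Distinguishing the cases $w^{p-1}\ge P$ and $w^{p-1}<P$ gives $w\le w^p/P+P^{1/(p-1)}$. So the first two terms of (10) add up to at least $\frac k4-P^{1/(p-1)}$. Altogether,
$$V\ge c\,\omega^2+\Big(\Pi^2-\beta\Pi|\nabla\ell|+\tfrac14|\nabla\ell|^2\Big)-\frac{C\,\Pi}{|x-y|}-CP^{\gamma+\beta}-P^{1/(p-1)} .$$

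The bracket is at least $(1-\beta)(\Pi^2+\frac14|\nabla\ell|^2)$. The last two terms are lower powers of $P$ than $\Pi^2=P^{\gamma+2\beta}$, so they can be absorbed at the cost of a constant. The term $C\Pi/|x-y|$ can be absorbed wherever $\Pi|x-y|\ge K$, for a large fixed $K$. Thus
$$V\ge c(\omega^2+|\nabla\ell|^2)-C(1+W_y),\qquad W_y=\frac\Pi{|x-y|}\mathbf 1_{\{\Pi|x-y|<K\}}.\tag{12}$$

*Step 3: choice of $y$.* Let $s=\frac n2+\frac1{\gamma+2\beta}$, so that $\frac n2<s<n$. For each $x$,
$$\int_{\mathbb R^n}W_y(x)^s\,dy=C\,\Pi(x)^{2s-n}=C\,P(x).$$
The $P_i$ are bounded in $L^1$. By Fubini's theorem we can choose $y_i\in B_{r_0/2}$ so that the corresponding functions $W_i$ are bounded in $L^s(\Omega)$.

*Step 4: compactness.* Let $u_i$ satisfy (9) for $g_i,P_i,F_i$, with $\|u_i\|_2=1$. Let $s'$ be the exponent conjugate to $s$. By (12),
$$\int\big(|\nabla u_i|^2+u_i^2|\nabla\ell_i|^2+\omega^2u_i^2\big)\le C+C\|u_i\|_{2s'}^2 .$$
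Since $2s'<\frac{2n}{n-2}$, the Sobolev inequality and interpolation show that the left side is bounded.

Pass to a subsequence along which $u_i\to u$ weakly in $\mathcal H$, strongly in $L^{2s'}$ and almost everywhere. Then $u\ne0$. We may also assume that $y_i$ converges and that, almost everywhere,
$$g_i\to g,\qquad w_i\to0,\qquad P_i\to1,\qquad dP_i\to0 .$$

The forms $u_i\,d\ell_i$ are bounded in $L^2$ and tend to zero almost everywhere. Hence $du_i-\frac12u_i\,d\ell_i\rightharpoonup du$ in $L^2$. The metrics converge boundedly almost everywhere, so
$$\int|\nabla u|_g^2\,dv_g\le\liminf\int|\nabla u_i-\tfrac12u_i\nabla\ell_i|_{g_i}^2\,dv_{g_i}.$$

Next, $F_i\to F_0$ and $dF_i\to dF_0$ almost everywhere. By (10), $\liminf V_iu_i^2\ge V_0u^2$ almost everywhere. By (12), the negative parts of $V_iu_i^2$ are at most $C(1+W_i)u_i^2$. These functions are uniformly integrable, because $W_i$ is bounded in $L^s$ and $u_i^2$ converges in $L^{s'}$. Fatou's lemma now gives (11). ∎

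### 3.3. Detecting the scalar curvature

**Lemma 8.** *Let $g$ be a $C^2$ metric with $R(g)(x_0)<k$. In suitable smooth coordinates centered at $x_0$, and for all small $r_0$, no nonzero $u\in\mathcal H$ satisfies (11).*

*Proof.* Use normal coordinates for a smooth metric $\bar g$ with the same $2$-jet as $g$ at $x_0$. Put $r=|x|$. Then $g-\bar g=o(r^2)$ and $\partial(g-\bar g)=o(r)$. Let $R_{ab}$ be the Ricci tensor at $x_0$, and let $Q=R_{ab}x^ax^b$.

Consider the vector field $Z=r\nabla r/|\nabla r|$, computed with $g$. For $\bar g$ this field equals $x$, by the Gauss lemma. Hence $Z=x+o(r^3)$ and $\partial Z=I+o(r^2)$. The usual expansion of a metric in normal coordinates gives
$$\operatorname{div}Z=n-\tfrac13Q+o(r^2),\qquad\|dx\|_g=\operatorname{tr}g^{-1/2}=n+\tfrac16Q+o(r^2).$$
We also have the exact relations
$$|Z|=r,\qquad Z(\omega)=r\omega'|\nabla r|,\qquad\|dF_0\|_g\le\omega\|dx\|_g+r\omega'|\nabla r|,$$
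where $\omega'=d\omega/dr\ge0$.

Define $\eta>0$ by $4(n+2)\eta=k-R(g)(x_0)$. Put
$$X=(\omega-\eta)Z+Y,\qquad Y^a=-\tfrac14R_{ab}x^b .$$
Then
$$\begin{aligned}\operatorname{div}X-\|dF_0\|_g&\ge\omega\big(-\tfrac12Q+o(r^2)\big)-n\eta-\tfrac14R(g)(x_0)+o(1),\\|F_0|^2-|X|^2&=\omega\big(\tfrac12Q+2\eta r^2+o(r^2)\big)+O(r^2).\end{aligned}$$
The $o$ and $O$ terms do not depend on $r_0$. For small $r_0$ we therefore have $\operatorname{div}X-|X|^2+V_0\ge\eta$ on $\Omega$.

For $u\in C_c^\infty(\Omega)$, expanding $\int|\nabla u+uX|^2\ge0$ gives
$$\int\big(|\nabla u|^2+V_0u^2\big)\ge\int(\operatorname{div}X-|X|^2+V_0)u^2\ge\eta\int u^2 .$$
By density, the inequality between the two outer terms holds on $\mathcal H$. ∎

**Proof of Theorem 2(b).** Suppose that $R(g)(x_0)<k<\kappa(x_0)$. Choose $\Omega$ as in Lemma 8, so small that $\kappa>k$ on $\overline\Omega$. After mollifying the $g_i$ as in Section 2, Proposition 7 applies. It contradicts Lemma 8. ∎

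## 4. Proof of Theorem 3

We identify a metric on a subset of $\mathbb R^n$ with its coefficient matrix. For a $C^{1,1}$ metric $h$ and a function $w\ge0$, put
$$E_p(h)=\int R(h)_-^p\,dx,\qquad[w]=\sup_{x,s}\ s^{2-n}\int_{B(x,s)}w .$$
Replacing $h$ by the matrix $h((x-z)/\sigma)$ multiplies $E_p$ by $\sigma^{n-2p}$ and preserves $[R(h)_-]$. By Hölder's inequality, $[w]\le C\|w\|_{n/2}$.

For a nonzero radial function $\chi\in C_c^\infty(\mathbb R^n)$ with $\chi\ge0$, let
$$\Phi_\chi=\Gamma*\chi-\Big(\int\chi\Big)\Gamma,$$
where $\Gamma>0$ is the fundamental solution of $-\Delta$. Then $-\Delta\Phi_\chi=\chi$ away from $0$. By Newton's theorem, $\Phi_\chi$ vanishes outside any ball $B_r$ containing $\operatorname{supp}\chi$. On any ball $B_r$ where $\chi=0$, it has the form $a-b|x|^{2-n}$ with $b>0$.

Call $(p,\Lambda)$ *flexible* if there are a fixed $m\in(0,1)$ and $C^{1,1}$ metrics $h_j$ on $\mathbb R^n$, all $\Lambda$-equivalent to $\delta$, such that
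$$h_j=(1-m|x|^{2-n})^\gamma\delta\ \text{ for }|x|\ge1,\qquad E_p(h_j)\to0 .$$
Such metrics have a fixed negative mass but arbitrarily little negative curvature in $L^p$.

### 4.1. Inserting negative masses

**Lemma 9.** *Let $(p,\Lambda')$ be flexible and let $\Lambda>\Lambda'$. For any smooth closed $(M,g)$ and any $\kappa\in\mathbb R$, there are smooth metrics $g_i\to g$ in measure, $\Lambda$-equivalent to $g$, with $(R(g_i)-\kappa)_-\to0$ in $L^p$. If $[R(h_j)_-]\le\vartheta$ for all $j$, we can also arrange that $\limsup_i\,[(R(g_i)-\kappa)_-]\le C(g)\vartheta$.*

*Proof.* Fix a small $\beta>0$, and then $\bar r>0$ small in terms of $\beta$. By Vitali's theorem, finitely many disjoint closed geodesic balls of radii at most $\bar r$ cover $M$ up to volume $\beta$. We modify $g$ in each of them.

Take normal coordinates on such a ball $B_r$. Cutting off $g-\delta$ gives a metric $g'$ equal to $\delta$ on $B_{r/2}$ and to $g$ near $\partial B_r$, with
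$$|g'-\delta|\le Cr^2,\qquad|\partial g'|\le Cr,\qquad|R(g')|\le C_0 .$$
Here $C$ and $C_0\ge\max|R(g)|$ depend only on $g$. Put $A=C_0+|\kappa|+1$.

Choose a radial $\chi$ with $0\le\chi\le1$, supported in $\{\beta<|x|<1\}$ and equal to $1$ on $\{2\beta\le|x|\le1-\beta\}$. Let $u=1+Ar^2\Phi_\chi(x/r)$. On $B_{\beta r}$,
$$u=\lambda\big(1-m|x/\rho|^{2-n}\big),\qquad\lambda=1+O(r^2),\qquad\rho=O(r^N).$$
Since $N>1$ and $\bar r$ is small, $\rho<\beta r$. Define
$$\tilde g=u^\gamma g'\ \text{ for }|x|\ge\rho,\qquad\tilde g=\lambda^\gamma h_j(x/\rho)\ \text{ for }|x|\le\beta r .$$
The two definitions agree on the overlap, and $\tilde g$ is $(\Lambda'+O(\bar r^2))$-equivalent to $g$. We call $B_\rho$ the *core*.

For $\beta r\le|x|\le r$ we have $u=1+O(r^2)$, and (2) gives
$$R(\tilde g)=R(g')+(n-1)\gamma A\,\chi(x/r)+O(r^2).$$
Hence there is a set $G\subset M$ of volume at most $C\beta$ such that $\tilde g=g+O(\bar r^2)$ outside $G$, and
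$$(R(\tilde g)-\kappa)_-\le A\mathbf 1_G+R(\tilde g)_-\mathbf 1_{\text{cores}} .$$
The last term tends to zero in $L^p$ as $j\to\infty$.

For the bound on $[\,\cdot\,]$, note first that $[A\mathbf 1_G]\le C\beta^{2/n}$. There is $s_0>0$, independent of $j$, such that a ball of radius at most $s_0$ meets at most one core. For these balls the cores contribute at most $C\vartheta$. For larger balls their contribution tends to zero as $j\to\infty$.

Now let $\beta\to0$, each time choosing $\bar r$ small and then $j$ large. Finally, approximate $\tilde g$ by smooth metrics in $W^{2,q}$ with $q>\max(n,p)$. This changes the metric arbitrarily little in $C^0$, and the scalar curvature arbitrarily little in $L^q$. ∎

### 4.2. Small distortion

**Lemma 10.** *There are constants $c,C>0$ depending only on $n$ such that, for $0<\varepsilon\le c$ and $1\le p\le1+c\varepsilon$, the pair $(p,1+C\varepsilon)$ is flexible, with $[R(h_j)_-]\le C\varepsilon$.*

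*Proof.* *Step 1: a packing.* Fix a small $r_*=r_*(n)>0$. There are $\alpha=\alpha(n)>0$ and disjoint balls $B(z_j,r_j)\Subset B_1$ with
$$r_j\le r_*,\qquad\sum r_j^n=1,\qquad\sum r_j^{n-\alpha}<\infty .\tag{13}$$

To see this, remove the inscribed ball from the unit cube, and tile the rest, up to a null set, by Whitney cubes. Their side lengths $l_k$ satisfy $\sum l_k^n<1$, and $\sum l_k^d<\infty$ for every $d>n-1$. So $\sum l_k^{n-\alpha}<1$ for some $\alpha\in(0,1)$. Repeating the procedure in every cube fills the unit cube, up to a null set, with balls whose radii have summable $(n-\alpha)$-th powers. Apply this to the Whitney cubes of $B_1$, each subdivided a fixed number of times. This proves (13).

*Step 2: concentrating the curvature in one ball.* For $\xi\in\mathbb R^n$ with $|\xi|\le\varepsilon$, define on $\overline B_1$
$$u_\xi=1+\xi\cdot x+\varepsilon|x|^2,\qquad H_\xi=u_\xi^\gamma\delta .$$
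Then $|R(H_\xi)|\le C\varepsilon$. Let $\Psi$ be the $C^{1,1}$ function
$$\Psi(x)=|x|^2-N\ \text{ for }|x|\le1,\qquad\Psi(x)=-\tfrac2{n-2}|x|^{2-n}\ \text{ for }|x|\ge1 .$$

For a ball $B(z,r)$ of the packing, define $a,\rho,\sigma$ by
$$a=\frac{u_\xi(z)+\varepsilon Nr^2}{1+\varepsilon N},\qquad a\rho^{n-2}=r^n,\qquad\sigma=a^{\gamma/2}\rho .$$
Then $a=1+O(\varepsilon)$ and $\sigma^{n-2}=ar^n$. For small $r_*$ and $\varepsilon$, we have $a\in[\frac12,2]$ and $\rho,\sigma\in[r^4,r/4]$. Put
$$w=u_\xi-\varepsilon r^2\,\Psi\Big(\frac{x-z}r\Big)+\varepsilon a\,\Psi\Big(\frac{x-z}\rho\Big).$$
This function is $C^{1,1}$ and equals $1+O(\varepsilon)$. Direct substitution shows:

* $w=u_\xi$ outside $B(z,r)$;
* $w$ is harmonic for $\rho<|x-z|<r$;
* $w(z+\rho y)=a\,u_{\xi'}(y)$ for $|y|\le1$, where $\xi'=\rho\nabla u_\xi(z)/a$ satisfies $|\xi'|\le\varepsilon$.

Let $T$ be a radial diffeomorphism about $z$, compactly supported in $B(z,r)$, that is the dilation by $a^{\gamma/2}$ on $B(z,r/2)$. We can choose it with $|DT-I|\le C\varepsilon$.

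The metric $T_*(w^\gamma\delta)$ is within $C\varepsilon$ of $\delta$ and equals $H_\xi$ outside $B(z,r)$. On the *core* $B(z,\sigma)$ it is exactly $H_{\xi'}((x-z)/\sigma)$. On the rest of $B(z,r)$ it is scalar flat. Because the core is an exact copy of a model metric, the distortion will not accumulate under iteration.

*Step 3: the gain.* Since $u_\xi$ is subharmonic, (13) gives
$$\sum r_j^nu_\xi(z_j)\le\frac1{|B_1|}\int_{B_1}u_\xi=1+\frac{n\varepsilon}{n+2}.$$
We may assume $Nr_*^2\le2/(n+2)$. Then
$$\sum\sigma_j^{n-2}=\sum a_jr_j^n\le\frac{1+\varepsilon}{1+N\varepsilon}\le1-2c_1\varepsilon$$
for some $c_1=c_1(n)>0$. If $8(p-1)\le\alpha$, then
$$\sigma_j^{-2(p-1)}\le r_j^{-8(p-1)}\le1+\frac{8(p-1)}\alpha r_j^{-\alpha}.$$
So (13) gives, for $1\le p\le1+c\varepsilon$ with $c$ small,
$$\sum\sigma_j^{n-2p}\le1-c_1\varepsilon .\tag{14}$$

*Step 4: iteration.* Let $\mathcal A_\xi$ be the set of $C^{1,1}$ metrics $h$ on $\overline B_1$ that equal $H_\xi$ near $\partial B_1$ and satisfy
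$$|h-\delta|\le C_1\varepsilon,\qquad E_1(h)\le C_1\varepsilon,\qquad[R(h)_-]\le C_2\varepsilon .$$
Here $R(h)_-$ is extended by zero, and $C_2\gg C_1\gg1$ depend only on $n$. In particular $H_\xi\in\mathcal A_\xi$.

Perform Step 2 in the first $J$ balls. On the $j$-th core, replace the metric by $h^{(j)}((x-z_j)/\sigma_j)$, for any choice of $h^{(j)}\in\mathcal A_{\xi_j'}$. The resulting metric $h$ satisfies, for $q\in\{1,p\}$,
$$E_q(h)\le\sum_{j\le J}\sigma_j^{n-2q}E_q(h^{(j)})+C\sum_{j>J}r_j^n .\tag{15}$$

We claim that $h\in\mathcal A_\xi$ for large $J$. The first bound follows from Step 2, and the second from (14) and (15). For the third, consider a ball $B(x,s)$.

* If $s\ge1$, use the second bound.
* If the ball meets a core with $r_j\ge4s$, it lies in $B(z_j,r_j)$. The bound for $h^{(j)}$ then applies by scaling.
* Otherwise $s<1$, and every core that it meets has $B(z_j,r_j)\subset B(x,9s)$. Hence
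$$\int_{B(x,s)}R(h)_-\le C\varepsilon s^n+2C_1\varepsilon(9s)^n\le C_2\varepsilon s^{n-2}.$$

This proves the claim. Now let $I=\sup_\xi\inf_{\mathcal A_\xi}E_p$, which is finite. By (14) and (15), $I\le(1-c_1\varepsilon)I$. So $I=0$.

Take a sequence in $\mathcal A_0$ with $E_p\to0$. Extend each metric outside $B_1$ by $(1+\varepsilon N+\varepsilon\Psi)^\gamma\delta$, and divide it by $(1+\varepsilon N)^\gamma$. These metrics have the required form, with $m=\frac{2\varepsilon}{(n-2)(1+\varepsilon N)}$. ∎

Lemmas 9 and 10 give **Theorem 3(a)**, on taking $\varepsilon$ to be a small dimensional multiple of $\Lambda-1$. Taking $p=1$, letting $\varepsilon\to0$ and passing to a diagonal sequence gives **Theorem 3(c)**.

### 4.3. Large distortion

**Lemma 11.** *If $1\le p<p_*$, then $(p,\Lambda)$ is flexible for some $\Lambda=\Lambda(n,p)$.*

*Proof.* Let $U=1-|x|^{2-n}$. For small $\tau>0$ put
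$$u=\tau S(U/\tau),\qquad H=u^\gamma\delta .$$
The function $u$ is smooth on $\mathbb R^n$ and $u\ge\tau$. It equals $\tau$ on $B_1$, and it equals $U$ where $U\ge2\tau$. So it is harmonic outside the shell $\Sigma=\{0\le U\le2\tau\}$, which has width $O(\tau)$. Moreover $|\partial u|\le C$, $|\partial^2u|\le C/\tau$, and $u\le2\tau$ on $\Sigma$. We will move all the negative curvature of $H$ into small copies of $H$.

Let $s=\beta\tau$, where $\beta=\beta(n)$ is small. Let $z_1,\dots,z_J$ be a maximal $s$-separated subset of $\Sigma$. Then $J\le C\beta^{-n}\tau^{1-n}$. Take a radial $\chi_1\ge0$ that is supported in $B_2$ and equals $1$ on $B_1$, and put
$$w=u+s\sum_j\Phi_{\chi_1}\Big(\frac{x-z_j}s\Big).$$
On $\Sigma\setminus\{z_j\}$ we have $-\Delta w\ge1/s-C/\tau\ge0$. Thus $w$ is superharmonic away from the points $z_j$.

The supports of the summands have bounded overlap. So on $B(z_j,s/2)$,
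$$w=u(z_j)-b_1s^{n-1}|x-z_j|^{2-n}+v_j,\qquad|v_j|+s|\partial v_j|+s^2|\partial^2v_j|\le Cs,$$
where $b_1>0$ and $C$ are independent of $\beta$ and $\tau$. On this ball, replace $v_j$ by
$$\zeta\Big(\frac{x-z_j}s\Big)v_j+s\,\Phi_{\chi_2}\Big(\frac{x-z_j}s\Big).$$
Here $\zeta$ is a cutoff that vanishes on $B_{1/5}$ and equals $1$ outside $B_{1/4}$. The radial function $\chi_2\ge0$ is supported in $\{\frac16<|x|<\frac13\}$. We take it so large on $\{\frac15\le|x|\le\frac14\}$ that it compensates for the Laplacian of the first term, which is $O(1/s)$.

The new function $\tilde w$ is superharmonic away from the $z_j$. Outside the balls $B(z_j,s/6)$ we have $|\tilde w-u|\le Cs$, so $\tilde w>0$ there. On $B(z_j,s/6)$,
$$\tilde w=a_j-bs^{n-1}|x-z_j|^{2-n}=a_j\,U\Big(\frac{x-z_j}{\rho_j}\Big),$$
with $b=b(n)>0$, $a_j\in[\tau/2,3\tau]$ and $\rho_j^{n-2}\le2b\beta s^{n-2}$. Fix $\beta$ so small that all of this holds and $2\rho_j<s/6$.

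On $B(z_j,2\rho_j)$, replace $\tilde w$ by $a_j\,u((x-z_j)/\rho_j)$. This makes $\tilde w$ smooth and positive. Push $\tilde w^\gamma\delta$ forward by radial diffeomorphisms, supported in the balls $B(z_j,s/6)$, that scale $B(z_j,2\rho_j)$ by the factor $a_j^{\gamma/2}<1$. We obtain a smooth metric $H'$ with these properties:

* $H'=H$ outside a compact subset of $B_2$;
* $H'=H((x-z_j)/\sigma_j)$ on the disjoint cores $B(z_j,2\sigma_j)$, where $\sigma_j=a_j^{\gamma/2}\rho_j\le C\tau^N$;
* $R(H')\ge0$ outside the cores.

Since $N(n-2p_*)=n-1$,
$$\sum_j\sigma_j^{n-2p}\le C\tau^{1-n+N(n-2p)}=C\tau^{2N(p_*-p)} .$$
Fix $\tau$ so small that this is at most $\frac12$.

Let $h_0=H$. Define $h_{k+1}$ to be $h_k((x-z_j)/\sigma_j)$ on the $j$-th core and $H'$ elsewhere. Every value of the matrix $h_k$ is a value of $H$ or of $H'$. So all the $h_k$ are $\Lambda$-equivalent to $\delta$ for a single $\Lambda$. Also $E_p(h_{k+1})\le\frac12E_p(h_k)$. The metrics $h_k(2x)$ show that $(p,\Lambda)$ is flexible, with $m=2^{2-n}$. ∎

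Lemmas 9 and 11 give **Theorem 3(b)**, which completes the proof of Theorem 3.

**Remark.** The sequence $h_k$ is locally eventually constant outside a self-similar Cantor set. This set has Minkowski dimension less than $n-2p$, because $\sum\sigma_j^{n-2p}<1$. The limit is an asymptotically flat $L^\infty$ metric of negative mass that is smooth with $R\ge0$ off the Cantor set. Letting $p\uparrow p_*$ shows that the dimension threshold $n-3+\frac2n$ in the positive mass theorem of [KWW] cannot be increased.
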